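\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\JJJ}{\mathcal{J}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\UUU}{\mathcal{U}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}

\begin{document}

\title[A Brin--Gromov theorem in nonpositive curvature]{A Brin--Gromov theorem in nonpositive curvature and uniqueness of equilibrium states for frame flows}
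\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brin and Gromov proved that the frame flow of a closed negatively curved manifold of odd dimension $n\neq7$ is ergodic. We extend their theorem to nonpositive curvature. Suppose that the curvature is negative at a single point, and that the metric is real analytic, or has nonpositive curvature operator, or has no open set covered by flat strips. Then the frame flow is topologically mixing and has a unique measure of maximal entropy. This measure is Bernoulli, as is the volume over the regular set. Uniqueness and the Bernoulli property also hold for equilibrium states of H\"older potentials that are constant on fibers and have a pressure gap.

In dimension three, the conclusions hold for every rank one metric that is real analytic or has negative Ricci curvature at one point, and for all rank one graph manifolds. The main tool is a regularity theorem for measurable invariant sections that does not require stable and unstable holonomies to be continuous.
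\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed, connected, oriented $C^\infty$ Riemannian manifold of dimension $n\geq3$ and sectional curvature $K\leq0$, with universal cover $X$ and fundamental group $\Gamma$. Let $g^t$ be the geodesic flow on $SM$, and $F^t$ the frame flow on the bundle $FM$ of oriented orthonormal frames. The projection $\pi:FM\to SM$ makes $F^t$ an extension of $g^t$ by $G=SO(n-1)$. We ask when $F^t$ is transitive and when its equilibrium states are unique.

For $K<0$, ergodicity of the volume was proved by Brin \cite{Br75} for $n=3$, and by Brin and Gromov \cite{BG} for all odd $n\neq7$. They show that non-ergodicity would reduce the structure group of the sphere $S_xM$, which is topologically impossible. Spatzier and Visscher \cite{SV} combined this obstruction with Liv\v sic regularity to prove uniqueness of equilibrium states. In even dimensions there are K\"ahler counterexamples, and ergodicity is known under pinching assumptions \cite{CLMS,ZZ}.

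For rank one manifolds, the geodesic flow is well understood \cite{Kn,BCFT}, but much less is known about the frame flow. Two asymptotic geodesics may now bound a strip of infinite area, so the holonomies used in Brin's argument need not exist or be continuous. Constantine \cite{Con} adapted that argument to manifolds of higher hyperbolic rank. Wang and Wu \cite{WW} proved uniqueness of equilibrium states under two assumptions: the curvature is \emph{bunched}, meaning that the sectional curvatures at each point are uniformly comparable, and $F^t$ is topologically transitive; see also \cite{LWW}. In this paper we prove transitivity, and much more, for large classes of rank one manifolds that need not be bunched.

Let $M$ have rank one, and write $SM=\Reg\sqcup\Sing$ for the regular and singular sets. By \cite{BCFT}, a potential $\varphi$ that is H\"older continuous or a multiple of the geometric potential, and satisfies $P(\Sing,\varphi)<P(\varphi)$, has a unique equilibrium state $\mu_\varphi$. This includes $\varphi=0$. We call a measure $\mu$ on $SM$ \emph{natural} if it is such a $\mu_\varphi$ or the normalized Liouville measure on $\Reg$. We write $\hat\mu$ for its $G$-invariant lift to $FM$.

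\begin{definition}
The frame flow has the \emph{Bernoulli lifting property} if, for every natural $\mu$, the measure $\hat\mu$ is Bernoulli and is the only $F^t$-invariant lift of $\mu$.
\end{definition}

This property implies that $F^t$ is topologically mixing, that the volume on $\pi^{-1}\Reg$ is ergodic, and that $\varphi\circ\pi$ has a unique equilibrium state for every $\varphi$ as above. In particular, $F^t$ has a unique measure of maximal entropy.

We will also use the following condition on the curvature tensor: for some $C>0$,
\begin{equation}\label{star}
|R(v,w)|^2\leq C\,|\langle R(v,w)w,v\rangle|\quad\text{for all }x\in M,\ v,w\in T_xM.\tag{$*$}
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{star} holds if the curvature operator is nonpositive. Hence it always holds for $n=3$. It also holds if the curvature is bunched, and in particular if $K<0$. Our main result is the following.

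\begin{thma}\label{thm:A}
Let $n\neq7$ be odd, and suppose that all sectional curvatures at some point of $M$ are negative. Assume one of the following:
\begin{enumerate}
\item the metric is real analytic;
\item no nonempty open subset of $X$ is covered by flat strips;
\item condition \eqref{star} holds.
\end{enumerate}
Then the frame flow has the Bernoulli lifting property.
\end{thma}

Under \eqref{star}, a point of negative curvature is not needed.

\begin{thma}\label{thm:B}
Let $n\neq7$ be odd, and let $M$ have rank one and satisfy \eqref{star}. If the metric is real analytic, or if some point of $X$ lies on no flat strip, then the frame flow has the Bernoulli lifting property.
\end{thma}

By rank rigidity, Theorem \ref{thm:B} applies in these dimensions to every analytic metric with nonpositive curvature operator and holonomy group $SO(n)$. Full holonomy is the criterion that Brin conjectured in negative curvature \cite[Conjecture 2.9]{Br82}. In dimension three we can go further.

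\begin{thma}\label{thm:C}
Let $M$ be a rank one $3$-manifold. Assume one of the following:
\begin{enumerate}
\item the metric is real analytic;
\item the Ricci curvature is negative at some point;
\item $\Gamma$ contains the product of $\ZZ$ with a nonabelian free group, as it does when $M$ is a graph manifold.
\end{enumerate}
Then the frame flow has the Bernoulli lifting property.
\end{thma}

In arbitrary dimension, transitivity is the only obstruction. The next result contains the frame flow theorem of \cite{WW}.

\begin{thma}\label{thm:D}
Let $M$ have rank one and satisfy \eqref{star}. The following are equivalent:
\begin{enumerate}
\item $F^t$ is topologically transitive;
\item $\hat\mu$ is ergodic for some natural $\mu$;
\item every natural measure has a unique invariant lift.
\end{enumerate}
For $n\geq4$, they are also equivalent to the Bernoulli lifting property.
\end{thma}

All four theorems rest on the following result. If $\hat\mu$ is not weakly mixing, then $FM/H$ has a measurable invariant section for some proper closed subgroup $H<G$. The precise meaning of invariance is given in \S\ref{sec:sections}.

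\begin{thma}\label{thm:E}
Let $M$ have rank one, let $\mu$ be natural, and let $u$ be a measurable invariant section of $FM/H$, defined $\mu$-almost everywhere.
\begin{enumerate}
\item If \eqref{star} holds, then $u$ agrees almost everywhere with a continuous invariant section over $\Reg$.
\item If regular vectors are dense in every weak stable leaf, then $FM/H$ has a continuous section over every compact subset of $\Reg$.
\end{enumerate}
\end{thma}

The idea is that any ray can be turned through an angle $O(1/T)$ so that, from time $T$ on, it follows a fixed orbit with exponential contraction. The strips between nearby rays of this kind have width $O(1/T)$ and effective length $T$. Their area is therefore bounded, and their total curvature is $O(1/T)$. Under \eqref{star}, this makes their holonomy $O(T^{-1/2})$. Under the density assumption, the area itself can be made small.

We do not settle every rank one metric. In Theorem \ref{thm:A}, the remaining case is that of non-analytic metrics that violate \eqref{star} and have an open set covered by flat strips. In dimension three, it is that of non-analytic metrics with everywhere degenerate Ricci tensor for which Theorem \ref{thm:C}(3) fails. The latter are local products near each nonflat point \cite{FZ}.

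\section{Preliminaries}
From now on $M$ has rank one. Sets and sections over $SM$ are identified with their lifts to $SX$, and $\tilde\mu$ is the lift of a measure $\mu$.

\subsection{Geometry of rank one manifolds}
For $v\in SX$, let $\gamma_v$ be its geodesic, $\bar\pi v=\gamma_v(0)$, and $v^\pm=\gamma_v(\pm\infty)\in\partial X$. Let $V(x,\xi)\in S_xX$ be the vector pointing to $\xi\in\partial X$. We use the following standard facts \cite{Ba82,Ba95,BCFT}.
\begin{enumerate}
\item[(G1)] The distance between two geodesics is a convex function of time. We have $V(\cdot,\xi)=-\nabla b_\xi$, where the Busemann function $b_\xi$ is convex and $C^2$. Its Hessian is bounded and continuous in $(x,\xi)$.
\item[(G2)] The set $\Reg$ is open and dense, and regular geodesics bound no flat strip. The group $\Gamma$ acts minimally on $\partial X$. The endpoints $\xi$ of regular axes are dense in $\partial X$, and for these every $V(x,\xi)$ is regular.
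\item[(G3)] Suppose $\gamma_v$ bounds no flat strip, and let $\UUU$ be a neighborhood of $v$. There are neighborhoods $U^\pm$ of $v^\pm$ in $X\cup\partial X$ such that each point of $U^-$ is joined to each point of $U^+$ by a geodesic with a tangent vector in $\UUU$.
\item[(G4)] For compact $\KKK\subset\Reg$ there are $\kappa\geq1$ and $\delta_0>0$ with the following property. If $z,z'$ are within $\delta\leq\delta_0$ of $v\in\KKK$, there is a vector $[z,z']$ within $\kappa\delta$ of $v$ whose endpoints are $z^-$ and $z'^+$.
\end{enumerate}
Here (G3) is \cite[Lemma III.3.1]{Ba95}, and (G4) expresses the transversality of the stable and unstable leaves on $\Reg$.

\begin{definition}
A vector $v$ is \emph{accessible} if there are points $y$ arbitrarily close to $\bar\pi v$ for which $V(y,v^+)$ is regular.
\end{definition}

Regular vectors are accessible. The hypothesis of Theorem \ref{thm:E}(2) says that all vectors are accessible.

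As in \cite{BCFT}, let $\lambda(v)\geq0$ be the smallest principal curvature at $\bar\pi v$ of the two horospheres of $v$. The function $\lambda$ is continuous and vanishes on $\Sing$. Stable Jacobi fields satisfy $|J|'\leq-\lambda|J|$, and $\int\lambda\,d\mu>0$ for every invariant $\mu$ with $\mu(\Reg)=1$ \cite[\S\S2--3]{BCFT}.

\begin{lemma}\label{lem:contract}
Suppose $\liminf_{t\to\infty}\frac1t\int_0^t\lambda(g^sw)\,ds>0$. For every $A>0$ there are $C,c>0$ such that, whenever $z^+=w^+$ and $d(\bar\pi z,\bar\pi w)\leq A$,
$$d(g^{t+\tau}z,g^tw)\leq Ce^{-ct}\qquad(t\geq0).$$
Here $\tau$ is chosen so that $g^\tau z$ is on the stable leaf of $w$.
\end{lemma}
\begin{proof}
Join $\bar\pi w$ to $\gamma_z(\tau)$ by a curve in the stable horosphere of length at most $\ell_0=\ell_0(A)$. Its length $\ell(t)$ after time $t$ is nonincreasing. For some $\eta>0$, the times with $\lambda(g^tw)\geq2\eta$ have positive lower density. At those times $\lambda\geq\eta$ along an initial arc of length $\min\{\ell(t),\rho\}$, where $\rho=\rho(\eta)>0$. Hence $\ell'\leq-\eta\min\{1,\rho/\ell_0\}\,\ell$ at those times. The lemma follows from (G1).
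\end{proof}

\subsection{Natural measures}
Every natural measure has full support, gives full measure to $\Reg$, and is Bernoulli. See \cite{Pe,BB,Bu} for the Liouville measure and \cite{BCFT,CaT,ALP,CCESW} for equilibrium states.

Let $\GGG(\eta)$ be the set of orbit segments $(v,t)$ such that
$$\int_0^\tau\lambda(g^sv)\,ds\geq\eta\tau\quad\text{and}\quad\int_0^\tau\lambda(g^{t-s}v)\,ds\geq\eta\tau\qquad(0\leq\tau\leq t).$$
Write $\Phi(v,t)=\int_0^t\varphi(g^sv)\,ds$, and let $B_t(v,\rho)$ be the Bowen ball. We need the Bowen and Gibbs properties on $\GGG(\eta)$; see \cite[\S4]{CT16}, \cite{BCFT} and \cite{CCESW}. For all small $\eta$, and all $\rho$ small depending on $\eta$, there is $Q$ such that
\begin{equation}\label{eq:gibbs}
|\Phi(v,t)-\Phi(w,t)|\leq Q,\qquad Q^{-1}\leq\mu_\varphi(B_t(v,\rho))\,e^{tP(\varphi)-\Phi(v,t)}\leq Q
\end{equation}
whenever $(v,t)\in\GGG(\eta)$, $t\geq Q$ and $w\in B_t(v,\rho)$.

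The next lemma is a global form of product structure. The use of Gibbs bounds for this purpose follows \cite{CCESW}.

\begin{lemma}\label{lem:product}
Let $\mu$ be natural and let $Z$ be an invariant Borel set of full measure. For $(\tilde\mu\times\tilde\mu)$-almost every $(v,w)$, every geodesic from $v^-$ to $w^+$ lies in $Z$.
\end{lemma}
\begin{proof}
For the Liouville measure this follows from absolute continuity of the Pesin laminations \cite{Pe}, whose leaves are the horospherical leaves by Lemma \ref{lem:contract}. Indeed, the complement of $Z$ has zero volume in almost every unstable leaf, and the weak stable Pesin manifolds through a null subset of a transversal form a null set.

Now let $\mu=\mu_\varphi$. For small $\eta$, the set
$$\Lambda=\Bigl\{v:\int_0^\tau\lambda(g^{\pm s}v)\,ds\geq\eta\tau\text{ for all }\tau\geq0\text{ and both signs}\Bigr\}$$
has positive measure, by the ergodic theorem. Choose $\rho$ so small that $\lambda$ changes by at most $\eta/2$ over distance $\rho$, and that \eqref{eq:gibbs} holds on $\GGG(\eta/6)$ at the scales $\rho$ and $5\rho$.

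Suppose the conclusion fails on a set of pairs of positive measure. By Lemma \ref{lem:contract}, the connecting geodesic converges to the orbit of $v$ in the past and to that of $w$ in the future. Flow $v$ backward and $w$ forward by large integer times, and apply Lusin's theorem. We obtain a compact set $B\subset\Lambda\times\Lambda$ of positive measure, a rational $L\geq0$, and a continuous map $z:B\to\Reg\setminus Z$ such that
$$d(g^{-s}z,g^{-s}v)<\rho,\qquad d(g^{L+s}z,g^sw)<\rho\qquad(s\geq0).$$
Let $U_t$ be the set of vectors whose orbits stay within $\rho$ of that of some $z\in z(B)$ during $[-t,L+t]$. These compact sets decrease with $t$. Since regular geodesics bound no flat strip, their intersection lies in the orbit of $z(B)$, which misses $Z$. Hence $\tilde\mu(U_t)\to0$.

Let $B^t=\{(v,w)\in B:g^{-t}v,\,g^tw\in\Lambda\}$. By mixing, the measure of $B^t$ tends to a positive limit. For $(v,w)\in B^t$ and $t\geq L$, the segments $(g^{-t}v,t)$, $(w,t)$ and $(g^{-t}z,2t+L)$ all belong to $\GGG(\eta/6)$.

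Choose a maximal family $(v_i,w_i)\in B^t$ in which any two pairs are at least $5\rho$ apart, either in the first coordinate at some time in $[-t,0]$, or in the second at some time in $[0,t]$. The corresponding products of Bowen balls of radius $5\rho$ cover $B^t$. The Bowen balls of radius $\rho$ about $z_i=z(v_i,w_i)$ for the time interval $[-t,L+t]$ are disjoint subsets of $U_t$. By \eqref{eq:gibbs},
$$(\tilde\mu\times\tilde\mu)(B^t)\leq C\sum_ie^{-2tP(\varphi)+\Phi(g^{-t}v_i,t)+\Phi(w_i,t)}\leq C'\tilde\mu(U_t),$$
with $C,C'$ independent of $t$. This is a contradiction.
\end{proof}

\subsection{Invariant sections}\label{sec:sections}
Let $W$ be a finite-dimensional unitary representation of $SO(n)$, and let $\EEE\to M$ be the associated bundle with the Levi-Civita connection. Let $o\in W$ be a unit vector whose stabilizer $H$ in $G$ is a proper subgroup. Set
$$\OOO_v=\{f\cdot o:f\in\pi^{-1}v\}\subset\EEE_{\bar\pi v}.$$
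Then $\OOO\to SM$ is a copy of $FM/H$. Parallel transport along any curve takes $\OOO_v$ to $\OOO_{v'}$, where $v'$ is the transport of $v$.

\begin{definition}
A section $u$ of $\OOO$ over an invariant set is \emph{invariant} if $e^{-i\theta t}u(g^tv)$ is parallel along $\gamma_v$ for all $v$ in that set. Here $\theta$ is a real constant, which must be zero unless $n=3$ and $G\cdot o=\{e^{is}o:s\in\RR\}$.
\end{definition}

\begin{lemma}\label{lem:section}
Let $\mu$ be natural. If $\hat\mu$ is not weakly mixing, then some bundle $\OOO$ has a measurable invariant section over an invariant set of full measure. If $\hat\mu$ is not ergodic, or if $n\geq4$, one can take $\theta=0$.
\end{lemma}
\begin{proof}
The eigenspaces of $F^t$ in $L^2(\hat\mu)$ are $G$-invariant, and $\mu$ is weakly mixing. By the Peter--Weyl theorem there are a nontrivial irreducible representation $W_0$ of $G$ and a nonzero measurable equivariant map $U:FM\to W_0$ with $U\circ F^t=e^{i\theta t}U$. In the non-ergodic case we may take $\theta=0$. By ergodicity of $\mu$ we may assume $|U|=1$.

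If $\dim W_0=1$, then $n=3$ and $U$ takes values in a circle that is a single orbit. Otherwise, replace $U$ by $U\otimes\bar U$. This map is flow invariant, so it takes values in a single $G$-orbit, which is not a point by Schur's lemma. Finally, every representation of $G$ embeds in the restriction of a representation of $SO(n)$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $\mu$ be natural. If $\hat\mu$ is ergodic, it is the only invariant lift of $\mu$. If it is weakly mixing, it is Bernoulli. The equilibrium states of $\varphi\circ\pi$ are exactly the invariant lifts of $\mu_\varphi$.
\end{lemma}
\begin{proof}
The average over $G$ of any invariant lift is $\hat\mu$, so the first claim follows from extremality of ergodic measures. The second is Rudolph's theorem that a weakly mixing compact group extension of a Bernoulli shift is Bernoulli \cite{Ru}, applied to $F^1$. The flow is isometric on fibers, so projection by $\pi$ preserves the entropy of invariant measures \cite{LW}. This gives the third claim.
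\end{proof}

A continuous section of $\OOO$ over $S_xM$ reduces the structure group of this sphere to $H$. The obstruction used in \cite{BG} therefore reads as follows.

\begin{theorem}[\cite{Le}; see also \cite{BG,CLMS}]\label{thm:top}
If $n\neq7$ is odd, then $\OOO$ has no continuous section over any sphere $S_xM$.
\end{theorem}

\subsection{Holonomy of thin strips}
For $x,y\in X$, $a\in\EEE_x$ and $b\in\EEE_y$, we define $|a-b|$ by parallel transport along the segment $[x,y]$. For unit vectors over a set of diameter $\delta$, the triangle inequality holds up to an error $O(\delta^2)$. Such errors will be absorbed without comment.

Wang and Wu \cite{WW} bound the holonomy of a strip by its total curvature, using bunching. Under \eqref{star}, the holonomy is bounded by the geometric mean of the total curvature and the area.

\begin{lemma}\label{lem:hol}
Let $\gamma_1,\gamma_2:[s,t]\to X$ be geodesics, and let $a_i$ be a unit parallel section of $\EEE$ along $\gamma_i$. Put $d(\tau)=d(\gamma_1(\tau),\gamma_2(\tau))$ and $\Delta(\tau)=|a_1(\tau)-a_2(\tau)|$. If the geodesics have unit speed, then
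\begin{equation}\label{eq:area}
|\Delta(t)-\Delta(s)|\leq C\int_s^td(\tau)\,d\tau.
\end{equation}
If \eqref{star} holds, then for arbitrary speeds, with one-sided derivatives,
\begin{equation}\label{eq:mean}
|\Delta(t)-\Delta(s)|\leq C\Bigl(\int_s^td(\tau)\,d\tau\Bigr)^{1/2}\bigl(d'(t)-d'(s)\bigr)^{1/2}.
\end{equation}
The constant $C$ depends only on $M$ and $W$.
\end{lemma}
\begin{proof}
Let $\sigma(\tau,\cdot):[0,1]\to X$ be the geodesic from $\gamma_1(\tau)$ to $\gamma_2(\tau)$. Put $J=\partial_\tau\sigma$ and $S=\partial_r\sigma$. The usual curvature bound for the holonomy around $\partial\sigma$ gives
$$|\Delta(t)-\Delta(s)|\leq C\int_s^t\int_0^1|R(J,S)|\,dr\,d\tau.$$
Now $|S|=d$, and for unit speeds $|J|\leq1$ by convexity. This proves \eqref{eq:area}.

Where $d>0$, the first and second variations of the energy $d^2/2$ are
$$dd'=\int_0^1\langle\nabla_rJ,S\rangle\,dr,\qquad dd''+(d')^2=\int_0^1\bigl(|\nabla_rJ|^2+|\langle R(J,S)S,J\rangle|\bigr)\,dr.$$
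The first identity gives $(d')^2\leq\int_0^1|\nabla_rJ|^2dr$. The second and \eqref{star} then give $\int_0^1|R(J,S)|^2dr\leq Cdd''$. Since $d$ is convex, $\int_s^td''\leq d'(t)-d'(s)$. Thus \eqref{eq:mean} follows from the Cauchy--Schwarz inequality.
\end{proof}

The lemma applies to the values of an invariant section along two unit speed geodesics, because the common factor $e^{i\theta t}$ does not affect $\Delta$.

\section{Proof of Theorem \ref{thm:E}}
\subsection{Redirecting a ray}
Fix $x_0\in X$.

\begin{lemma}\label{lem:exit}
Let $\zeta_0\in\partial X$. There are $r,A>0$ and a compact set $\KKK_0\subset\Reg\subset SM$ with the following property. For every $v\in SX$ and $T\geq A$, there is $h\in\Gamma$ such that $v'=V(\bar\pi v,h\zeta_0)$ satisfies
$$d(\gamma_{v'}(T),\gamma_v(T))\leq r,\qquad d(\gamma_{v'}(T),hx_0)\leq A,\qquad g^Tv'\in\KKK_0.$$
In particular, $\angle(v,v')\leq2r/T$. If all vectors are accessible, then $r$ can be chosen arbitrarily small, with $A$ and $\KKK_0$ depending on $r$.
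\end{lemma}
\begin{proof}
Let $\Omega\subset X$ be compact with $\Gamma\Omega=X$. The sets
$$\{w^-:w\in\Reg,\ d(\bar\pi w,x_0)<s\},\qquad s>0,$$
are open and increasing. By minimality they cover $\partial X$, so one of them equals $\partial X$. Hence for some $r$, every $(y,\xi)\in\Omega\times\partial X$ admits a regular $w$ with $w^-=\xi$ and $d(\bar\pi w,y)<r/2$. If all vectors are accessible, this holds for every $r>0$.

Choose a compact neighborhood $\UUU\subset\Reg$ of $w$ and a neighborhood $N$ of $y$ such that all points of $\bar\pi\UUU$ are within $r/2$ of all points of $N$. Take $U^\pm$ from (G3), and $h\in\Gamma$ with $h\zeta_0\in U^+$. Finitely many sets $N\times U^-$ cover $\Omega\times\partial X$. They also cover all $(y,x)\in\Omega\times X$ with $d(x,y)$ large.

Given $v$ and large $T$, translate by $\Gamma$ so that $\gamma_v(T)\in\Omega$. Then $(\gamma_v(T),\bar\pi v)$ lies in one of these sets. The ray from $\bar\pi v$ to the corresponding $h\zeta_0$ has a tangent vector in $\UUU$, at a time within $r/2$ of $T$. Since only finitely many $\UUU$ and $h$ occur, the three assertions follow. The angle bound follows by comparison with the Euclidean plane.
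\end{proof}

\subsection{Approximation by good vectors}
Let $\mu$ and $u$ be as in Theorem \ref{thm:E}. Choose a compact set $\mathcal L\subset SM$ with $\mu(\mathcal L)>1/2$ on which $u$ is continuous. Let $Z$ be an invariant set of full measure on which $u$ is defined, and on which the forward and backward Birkhoff averages of $\lambda$ and $\mathbf 1_{\mathcal L}$ converge to their integrals.

By Lemma \ref{lem:product}, Fubini's theorem and the countability of $\Gamma$, there are $v_0,w_0\in Z$ such that $\xi_0=v_0^-$ and $\zeta_0=w_0^+$ satisfy:
\begin{enumerate}
\item[(Z1)] every geodesic from $\Gamma\xi_0$ to $\Gamma\zeta_0$ lies in $Z$;
\item[(Z2)] for almost every $v$, every geodesic from $v^-$ to $\Gamma\zeta_0$ lies in $Z$.
\end{enumerate}
Call $z\in SX$ \emph{$(T,A)$-good} if there are $h_\pm\in\Gamma$ with
$$z^-=h_-\xi_0,\qquad z^+=h_+\zeta_0,\qquad d(\gamma_z(\pm T),h_\pm x_0)\leq A.$$
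This notion is $\Gamma$-invariant, and good vectors lie in $Z$.

\begin{lemma}\label{lem:good}
For every compact $\KKK\subset\Reg$ there is $C_{\KKK}$ such that the following hold.
\begin{enumerate}
\item Let $r,A$ satisfy Lemma \ref{lem:exit} for both $\xi_0$ and $\zeta_0$. For large $T$, every $v\in\KKK$ is within $C_{\KKK}r/T$ of a $(T,A+1)$-good vector.
\item Let $A>0$. Let $z$ be $(T_1,A)$-good and $z'$ be $(T_2,A)$-good, with $1\leq T_1,T_2\leq T$. If both are within a sufficiently small distance $\delta$ of a vector in $\KKK$, then
$$|u(z)-u(z')|\leq C_{\KKK}\delta T+C_{\KKK,A}\,\delta|\log\delta|.$$
Under \eqref{star}, the term $\delta T$ can be replaced by $\delta\sqrt T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Lemma \ref{lem:exit} to $v$ with $\zeta_0$, and to $-v$ with $\xi_0$. This gives vectors $v_+,v_-$ within $2r/T$ of $v$, with $v_+^+\in\Gamma\zeta_0$ and $v_-^-\in\Gamma\xi_0$. By (G4), $z=[v_-,v_+]$ is within $2\kappa r/T$ of $v$. The distance between asymptotic rays does not increase, so $z$ is $(T,A+1)$-good for large $T$.

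(2) Let $z''=[z,z']$, which lies in $Z$ by (Z1). We compare $u(z'')$ with $u(z')$. The comparison with $u(z)$ is the same in reversed time.

Flow $z''$ for a time $O(\delta)$ to put it on the stable leaf of $z'$. This changes $u(z'')$ by $O(\delta)$. Put
$$d(t)=d(\gamma_{z'}(t),\gamma_{z''}(t)),\qquad\Delta(t)=|u(g^tz')-u(g^tz'')|.$$
The function $d$ is nonincreasing, and $d(0)$ and $|d'(0)|$ are $O(\delta)$, with constants independent of $A$. By Lemma \ref{lem:hol}, $|\Delta(T)-\Delta(0)|$ is $O(\delta T)$ in general and $O(\delta\sqrt T)$ under \eqref{star}.

At time $T_2$, both geodesics are within $A+1$ of $h_+x_0$, and both end at $h_+\zeta_0$. Lemma \ref{lem:contract}, applied to $w_0$, gives $d(t)\leq C_Ae^{-c_A(t-T)}$ for $t\geq T$. By \eqref{eq:area}, for all $t\geq T$,
$$|\Delta(t)-\Delta(T)|\leq C\int_0^\infty\min\{d(0),C_Ae^{-c_As}\}\,ds\leq C_{\KKK,A}\,\delta|\log\delta|.$$
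Both orbits visit $\mathcal L$ with frequency greater than $1/2$, so they visit it simultaneously at arbitrarily large times. Hence $\liminf_{t\to\infty}\Delta(t)=0$, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
(1) Let $\KKK\subset\Reg$ be compact and $v\in\KKK$. By Lemma \ref{lem:good}(1), for some $A$ independent of $v$ and all large $j$, there are $(2^j,A)$-good vectors $z_j$ with $d(z_j,v)\leq A2^{-j}$. Lemma \ref{lem:good}(2) gives
$$|u(z_j)-u(z_{j+1})|\leq C2^{-j/2}.$$
Thus $u(z_j)$ converges to some $\bar u(v)\in\OOO_v$, with error $O(2^{-j/2})$ uniformly on $\KKK$.

The same estimate shows that the limit does not depend on the sequence or on $A$. It also shows that $|\bar u(v)-\bar u(v')|\leq C2^{-j/2}$ for $v,v'\in\KKK$ with $d(v,v')\leq2^{-j}$. So $\bar u$ is a continuous section over $\Reg$. For fixed $t$, the vectors $g^tz_j$ form a sequence of the same kind for $g^tv$, with a larger $A$. Hence $\bar u$ is invariant.

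For almost every $v$, the vectors $v$ and $[v,z_j]$ lie in $Z$, by (Z2). The proof of Lemma \ref{lem:good}(2) gives $|u([v,z_j])-u(z_j)|\to0$. The same proof in reversed time, with $T=0$ and Lemma \ref{lem:contract} applied to $-v$, gives $|u([v,z_j])-u(v)|\to0$. Therefore $\bar u(v)=u(v)$.

(2) Choose $\eps>0$ such that the nearest point projection onto $\OOO_v$ is defined on its $\eps$-neighborhood in $\EEE_{\bar\pi v}$ and is jointly continuous. Given $\KKK$, use Lemma \ref{lem:exit} with $r$ so small that $2C_{\KKK}^2r<\eps/2$. This fixes $A$. Let $T$ be large and put $\delta=C_{\KKK}r/T$.

By Lemma \ref{lem:good}(1), finitely many balls $B_i$ of radius $2\delta$, centered at $(T,A+1)$-good vectors $z_i$, cover $\KKK$. For $v\in B_i\cap\KKK$, let $a_i(v)$ be the transport of $u(z_i)$ to $\bar\pi v$. It depends continuously on $v$ and is within $O(\delta)$ of $\OOO_v$. On overlaps, Lemma \ref{lem:good}(2) gives
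$$|a_i(v)-a_j(v)|\leq2C_{\KKK}^2r+o(1)\qquad\text{as }T\to\infty.$$
For large $T$, the average of the $a_i(v)$ with respect to a partition of unity is therefore within $\eps$ of $\OOO_v$. Its projection is the required section.
\end{proof}

\section{Applications}
\subsection{Transitivity and uniqueness}
\begin{proof}[Proof of Theorem \ref{thm:D}]
A unique lift of an ergodic measure is ergodic, so (3) implies (2). Since $\hat\mu$ has full support, (2) implies (1).

Assume (1). Suppose that some $\hat\mu$ is not ergodic, or that $n\geq4$ and some $\hat\mu$ is not weakly mixing. Lemma \ref{lem:section} and Theorem \ref{thm:E}(1) give a continuous invariant section over $\Reg$ with $\theta=0$. It defines a nonconstant, continuous, flow invariant map from the open set $\pi^{-1}\Reg$ to $W$. This contradicts transitivity. Lemma \ref{lem:lift} completes the proof.
\end{proof}

\subsection{Odd-dimensional manifolds}
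\subsubsection{Accessible vectors}

\begin{lemma}\label{lem:strips}
If $\gamma_v$ bounds no flat strip, then $v$ is accessible. If flat strips cover no nonempty open subset of $X$, then all vectors are accessible.
\end{lemma}
\begin{proof}
By (G2) and (G3), there are geodesics from endpoints of regular axes to $v^+$ passing arbitrarily close to $\bar\pi v$, and they are regular. For the second claim, apply the first to $V(y,v^+)$, where $y$ is close to $\bar\pi v$ and lies on no flat strip.
\end{proof}

The next proof borrows two ideas. One is the use of the finite volume of invariant subanalytic sets, from Bangert and Schroeder \cite{BS}. The other is the use of the holonomy group, from the proof of rank rigidity \cite{Ba95}.

\begin{proposition}\label{prop:analytic}
If the metric is real analytic, then all vectors are accessible.
\end{proposition}
\begin{proof}
Identify the orthogonal complement of the flow direction in $T_vSM$ with the space $\JJJ_v$ of normal Jacobi fields. It carries the norm $\|J\|^2=|J(0)|^2+|J'(0)|^2$ and the invariant symplectic form $\omega(J_1,J_2)=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle$.

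Let $\PPP_v\subset\JJJ_v$ consist of the parallel fields. The Jacobi operator is semidefinite and analytic in time. So $\PPP_v$ is identified with the kernel of its integral over $\gamma_v|_{[0,1]}$, taken in a parallel frame. In particular, $\Sing$ is an analytic set.

Call a set $\{V(y,\xi):y\in\Omega\}$, with $\Omega\subset X$ open and nonempty, a \emph{patch}. Suppose some vector is not accessible, so that $\Sing$ contains a patch. Among the closed, invariant, subanalytic subsets of $\Sing\subset SM$ containing a patch, choose one, $S$, of minimal dimension $m$. Since $\Reg$ is dense, $m<2n-1$.

Where $S$ is an analytic $m$-manifold, let $\CCC_v\subset\JJJ_v$ be the $\omega$-orthogonal complement of $T_vS\cap\JJJ_v$. Let $S'$ be the set of such points near which $\dim(\CCC_v\cap\PPP_v)$ and the rank of $\omega|_{\CCC_v}$ are constant. By standard properties of subanalytic sets \cite{DM,BS}, the set $S$ has finite $m$-volume, and $S\setminus S'$ is subanalytic of dimension less than $m$. The latter set is also closed and invariant.

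By minimality, the patch meets $S'$ at some $v_1$. Then $T_{v_1}S$ contains the space $E^s$ of stable Jacobi fields. This space is Lagrangian, so $\CCC_{v_1}\subset E^s$. It follows that $\omega$ vanishes on $\CCC_v$ for $v\in S$ near any point of the orbit of $v_1$.

We claim that $\CCC_{v_1}\subset\PPP_{v_1}$. On $E^s$, the form $\langle J(t),J'(t)\rangle$ is nonpositive and nondecreasing in $t$, and its kernel is $\PPP_{v_1}$ for sufficiently negative $t$. Write $\CCC_v$ as the orthogonal sum $(\CCC_v\cap\PPP_v)\oplus\CCC'_v$. If the claim fails, then for $v\in S$ near a suitable point of the orbit of $v_1$, we have $\CCC'_v\neq0$ and
$$\langle J(0),J'(0)\rangle\leq-c\|J\|^2\qquad(J\in\CCC'_v)$$
for some $c>0$. Convexity gives $|J(-t)|\geq ct\|J\|$ for these fields. The two summands remain orthogonal under the flow, since $\langle E,J'\rangle=\omega(E,J)=0$ for $E\in\CCC_v\cap\PPP_v$. Hence the Jacobian of $g^{-t}$ on $\CCC_v$ tends to infinity, uniformly on an open subset of $S'$.

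This Jacobian equals the one on $T_vS$. Indeed, the flow preserves volume, and $\omega$ identifies $\CCC_v$ isometrically with the annihilator of $T_vS$. This contradicts the finite volume of $S$ and proves the claim.

By the definition of $S'$, we now have $\CCC_v\subset\PPP_v$ for all $v\in S$ near $v_1$. Fields with $J'(0)=0$ are $\omega$-orthogonal to $\PPP_v$. So all horizontal vector fields on $SM$, and therefore all their brackets, are tangent to $S$ near $v_1$.

Since $M$ has rank one, $X$ is irreducible and is not a symmetric space of higher rank. By the Berger--Simons theorem \cite{Si}, its holonomy group is transitive on unit spheres. Thus any two points of $SM$ are joined by a horizontal curve. By Nagano's theorem \cite{Na}, the analytic horizontal fields and their brackets then span every tangent space of $SM$. Hence $m=2n-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
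If the curvature is negative at $x$, then $S_xM\subset\Reg$, and in particular $M$ has rank one. Suppose some $\hat\mu$ is not weakly mixing, and take the section given by Lemma \ref{lem:section}.

In cases (1) and (2), all vectors are accessible by Proposition \ref{prop:analytic} and Lemma \ref{lem:strips}, so Theorem \ref{thm:E}(2) applies. In case (3), Theorem \ref{thm:E}(1) applies. Either way $\OOO$ has a continuous section over $S_xM$, contradicting Theorem \ref{thm:top}. We conclude by Lemma \ref{lem:lift}.
\end{proof}

\subsubsection{Crossing the singular set}
Assume \eqref{star}, and let $u$ be a continuous invariant section over $\Reg$. We do not know that $u$ extends continuously to accessible singular vectors. However, its values on nearby asymptotic geodesics are close in the distant future, and this suffices.

\begin{lemma}\label{lem:future}
For every $\eps>0$ and all sufficiently small $\delta>0$, the following holds. For each compact $\KKK\subset\Reg$ there is $T$ such that
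$$|u(g^Tv)-u(g^Tw)|<\eps$$
whenever $v,w\in\KKK$, $v^+=w^+$ and $d(\bar\pi v,\bar\pi w)\leq\delta$.
\end{lemma}
\begin{proof}
Fix any $\zeta_0$, and take $r,\KKK_0$ from Lemma \ref{lem:exit}. Let $\delta<\min\{r,1\}/2$. Apply that lemma to $v$ at time $T/\delta$ to obtain $v'$, and put $w'=V(\bar\pi w,v'^+)$. Below, the constants in $O(\cdot)$ are independent of $\KKK$, $\delta$ and $T$.

For each of the pairs $(v,v')$ and $(w,w')$, the distance function satisfies $d(0)=0$ and $d(T/\delta)\leq2r$. The initial angles tend to zero as $T\to\infty$, so the initial values of $u$ differ by $o(1)$, uniformly on $\KKK$. By convexity, $d\leq2r\delta$ and $0\leq d'\leq4r\delta/T$ on $[0,T]$. Hence \eqref{eq:mean} gives
$$|u(g^Tv)-u(g^Tv')|+|u(g^Tw)-u(g^Tw')|=O(\delta)+o(1).$$

For the pair $(v',w')$, the distance is nonincreasing and at most $\delta$. Thus $|d'(T)|\leq\delta/T$, and the integral of $d$ over $[T,T/\delta]$ is at most $T$. By \eqref{eq:mean},
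$$|u(g^Tv')-u(g^Tw')|\leq O(\sqrt\delta)+|u(g^{T/\delta}v')-u(g^{T/\delta}w')|.$$
The last two vectors are $O(\delta)$ apart by (G1), and the first lies in the fixed compact set $\KKK_0$. So the last term tends to zero with $\delta$, independently of $\KKK$ and $T$. Choose $\delta$ small and then $T$ large.
\end{proof}

\begin{proposition}\label{prop:extend}
Let $D\subset S_xX$ be a compact set of accessible vectors, and let $D_0\subset D\cap\Reg$ be compact. Then $\OOO$ has a continuous section over $D$ that agrees with $u$ on $D_0$.
\end{proposition}
\begin{proof}
Take $\eps$ small and $\delta$ as in Lemma \ref{lem:future}. Cover $D$ by finitely many open sets $U_i\subset S_xX$, with points $y_i$ within $\delta/2$ of $x$, such that $V(y_i,v^+)$ is regular for all $v\in\overline{U_i}$. We can arrange that $y_0=x$, that $D_0\subset U_0$, and that no other $U_i$ meets $D_0$. Let $\KKK$ be the compact set of all these regular vectors, and take $T$ from Lemma \ref{lem:future}.

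For $v\in U_i$, transport $e^{-i\theta T}u(g^TV(y_i,v^+))$ to $\gamma_v(T)$, and then back along $\gamma_v$ to $x$. Call the result $a_i(v)$. It is continuous in $v$ and lies within $O(\delta)$ of $\OOO_v$. Moreover, $a_0=u$, and $|a_i-a_j|\leq\eps+O(\delta^2)$ on overlaps. Average by a partition of unity and project to $\OOO_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:analytic} or Lemma \ref{lem:strips}, some sphere $S_xX$ consists of accessible vectors. If some $\hat\mu$ is not weakly mixing, then Lemma \ref{lem:section}, Theorem \ref{thm:E}(1) and Proposition \ref{prop:extend} give a continuous section over this sphere. This contradicts Theorem \ref{thm:top}. We conclude by Lemma \ref{lem:lift}.
\end{proof}

\subsection{Three-manifolds}
This subsection proves Theorem \ref{thm:C}. Condition \eqref{star} holds automatically, so case (1) follows from Theorem \ref{thm:B}. For the other cases, suppose that some $\hat\mu$ is not weakly mixing. Then there is a continuous invariant section $u$ of $\OOO$ over $\Reg$, where $H<SO(2)$ is cyclic of some finite order $k$. By Lemma \ref{lem:lift}, it suffices to reach a contradiction.

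\subsubsection{Negative Ricci curvature at a point}
Let the Ricci curvature be negative at $x$. By Theorem \ref{thm:A}, we may assume that every point has a plane of zero curvature. Then the curvature operator has a one-dimensional kernel near $x$. So on a small closed ball about $x$ there is a unique flat plane $\Pi(y)\subset T_yX$, with a smooth unit normal $\nu$. All singular vectors over this ball lie in $\Pi$. Put $N=\nabla_\nu\nu$.

For a unit vector $v\in\Pi$ we have $\operatorname{Hess}b_{v^+}(\nu,\nu)>0$. Otherwise the stable Jacobi field with initial value $\nu$ would have constant norm for $t\geq0$, and $v,\nu$ would span a second flat plane. By compactness, this Hessian is at least some $c>0$.

For $\xi\in\partial X$, let $f_\xi(y)=\langle V(y,\xi),\nu(y)\rangle$. At a zero $y$ of $f_\xi$, with $v=V(y,\xi)$, we have
\begin{equation}\label{eq:sign}
\partial_\nu f_\xi=-\operatorname{Hess}b_\xi(\nu,\nu)+\langle v,N\rangle\leq-c+\langle v,N\rangle.
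\end{equation}
The vector $V(y',\xi)$ is regular wherever $f_\xi(y')\neq0$. Therefore every unit $v\in\Pi$ with $\langle v,N\rangle<c$ is accessible.

Choose a unit vector $p_0\in\Pi(x)$ orthogonal to $N$. By \eqref{eq:sign}, $f_{p_0^+}$ changes sign at $x$ along the integral curve of $\nu$. Let $\xi$ be an endpoint of a regular axis sufficiently close to $p_0^+$. Then $f_\xi$ has a zero $y$ close to $x$. The vector $p=V(y,\xi)\in\Pi(y)$ is regular by (G2), and satisfies $|\langle p,N\rangle|<c$.

Choose a unit $q\in\Pi(y)$ orthogonal to $p$ with $\langle q,N\rangle\leq0$, and let
$$D=\{v\in S_yX:\langle v,q\rangle\geq0\}.$$
Every $v\in D\cap\Pi$ satisfies $\langle v,N\rangle<c$, so the whole hemisphere $D$ is accessible. Its boundary meets $\Pi$ only in $\pm p$, and hence is regular.

Proposition \ref{prop:extend} extends $u|_{\partial D}$ over $D$. Apply it also to $v\mapsto u(-v)$, which is an invariant section of the bundle with fibers $\OOO_{-v}$. This extends $u|_{\partial D}$ over $-D$. The two extensions form a section over $S_yX$, contradicting Theorem \ref{thm:top}. This proves case (2).

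\subsubsection{Product blocks}
Let $h\in\Gamma\setminus\{1\}$ commute with a nonabelian free group. The union of the axes of $h$ is a convex set $Y\times\RR$, on which $h$ is the vertical translation by some $\ell>0$. The centralizer of $h$ preserves this splitting, translates the factor $\RR$, and acts cocompactly \cite{BH,Rua}.

Since $X$ is not flat, $Y$ contains no flat plane. So $Y$ is Gromov hyperbolic \cite[Theorem III.H.1.5]{BH}. Its ideal boundary is infinite, since otherwise the centralizer would have polynomial growth. In particular, $Y$ is two-dimensional. The isometry induced by $h$ on the space of all lines parallel to its axes fixes $Y$, which has nonempty interior, so it is the identity. Thus every such line lies in $Y\times\RR$.

Let $\xi^\pm$ be the endpoints of the axes. If $\gamma$ is a ray to $\xi^+$, then $h^{-m}\gamma(\cdot+m\ell)$ subconverges to one of these lines. By convexity, $d(\gamma(t),(a,c+t))\to0$ for some $(a,c)\in Y\times\RR$. Let $A^+\subset Y$ be the set of points $a$ obtained from rays with regular initial vector. Define $A^-$ in the same way using $\xi^-$. These sets are nonempty, as the proof of Lemma \ref{lem:exit} shows, and invariant under the centralizer. Hence each accumulates at every ideal point of $Y$.

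\begin{lemma}\label{lem:quad}
For $a_1,a_2\in A^+$ and $b_1,b_2\in A^-$, the holonomy of the geodesic quadrilateral $a_1b_1a_2b_2$ in $Y$ is a rotation by a multiple of $2\pi/k$.
\end{lemma}
\begin{proof}
Choose regular rays from points $y_i$ asymptotic to $t\mapsto(a_i,c_i+t)$, and from points $y'_j$ asymptotic to $t\mapsto(b_j,c'_j-t)$, in the above sense. Let $\gamma_{ij}$ be the geodesic from $y_i$ to $h^my'_j$. Let $\sigma_{ij}$ be the geodesic from $(a_i,c_i)$ to $(b_j,c'_j+m\ell)$. Parametrize both by $[0,1]$.

As $m\to\infty$, the initial unit tangent of $\gamma_{ij}$ tends to $V(y_i,\xi^+)$. Its final unit tangent, translated by $h^{-m}$, tends to $-V(y'_j,\xi^-)$. Comparing $\gamma_{ij}$ and $\sigma_{ij}$ at a large fixed distance from each end, and using convexity, we obtain
$$\operatorname{length}\gamma_{ij}=m\ell+c'_j-c_i+o(1),\qquad d(\gamma_{ij}(\tau),\sigma_{ij}(\tau))\to0,$$
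the latter locally uniformly for $\tau\in(0,1)$.

For large $m$, the geodesic $\gamma_{ij}$ is regular. Let $e_{ij}$ be the parallel section along it whose initial value is $e^{-i\theta c_i}$ times that of $u$. Its final value is $e^{-i\theta(m\ell+c'_j)}$ times that of $u$, up to $o(1)$. By continuity of $u$, the two sections meeting at each of the four corners agree there up to $o(1)$.

Fix a small $\eps>0$. By \eqref{eq:mean}, on $[\eps,1-\eps]$ the section $e_{ij}$ is within $o(1)$ of a unit parallel section $e'_{ij}$ along $\sigma_{ij}$. The distance between $\gamma_{i1}$ and $\gamma_{i2}$ vanishes at $\tau=0$ and is bounded at $\tau=1$. So \eqref{eq:mean} shows that $|e_{i1}-e_{i2}|$ changes by $O(\eps)$ on $[0,\eps]$. The same holds for $e'_{i1},e'_{i2}$, and at the other two corners.

Thus the holonomy around the four $\sigma_{ij}$ moves $e'_{11}(0)$ by $O(\eps)+o(1)$. This holonomy is the rotation about the vertical vector $\partial_t$ through the holonomy angle of $a_1b_1a_2b_2$, which is independent of $m$. The unit tangent of $\gamma_{11}$ at $\tau=1/2$ becomes vertical as $m\to\infty$, so $e'_{11}(0)$ is within $o(1)$ of $\OOO_{\partial_t}$. Letting $m\to\infty$ and then $\eps\to0$, we find that the rotation fixes a point of $\OOO_{\partial_t}\cong SO(2)/H$. It therefore belongs to $H$.
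\end{proof}

Modulo $\pi$, the holonomy angle of a geodesic quadrilateral in $Y$ is a signed sum of its vertex angles. Fix $b_1\in A^-$, and let $a_1,a_2,b_2$ tend to three distinct ideal points $\zeta_1,\zeta_2,\zeta_3$ of $Y$. By hyperbolicity, the two sides leaving each of these three vertices stay a bounded distance apart for longer and longer times. So these three angles tend to zero. Lemma \ref{lem:quad} then gives
$$\angle_{b_1}(\zeta_1,\zeta_2)\in\tfrac{\pi}{k}\ZZ$$
for all distinct ideal points $\zeta_1,\zeta_2$. But $Y$ has infinitely many ideal points, and they determine distinct directions at $b_1$. This contradiction proves case (3) and completes the proof of Theorem \ref{thm:C}. \qed

\end{document}
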